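\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,fullpage}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{fact}[teo]{Fact}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{lem}[teo]{Lemma}
\newtheorem*{ThmA}{Theorem A}
\newtheorem*{ThmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{defin}[teo]{Definition}
\newtheorem*{convention}{Convention}
\theoremstyle{remark}
\newtheorem{rmk}[teo]{Remark}
\numberwithin{equation}{section}

\newcommand{\bbA}{\mathbb A}
\newcommand{\bbP}{\mathbb P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
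\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\ov}{\overline}
\newcommand{\un}{\underline}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sing}{Sing}
\newcommand{\sm}{\mathrm{sm}}

\title[Symmetric differentials of degenerations]{On the symmetric differentials of degenerations of rationally connected varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the special fiber of a flat projective family of mixed characteristic whose geometric generic fiber is rationally connected. We prove that its symmetric differentials and its jet differentials vanish on the smooth locus, even after a twist by the dual of a nef vector bundle. Nothing is assumed about the residue characteristic, the ramification of the base or the singularities. As an application, we prove Kodaira vanishing in degree one for normal special fibers, and in particular for all smooth Fano varieties of dimension at least two that lift to characteristic zero.
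\end{abstract}

\maketitle

\section{Introduction.}

Let $R$ be a complete discrete valuation ring with fraction field $K$ of characteristic zero and algebraically closed residue field $k$ of characteristic $p>0$. Let $\cX\to\Spec R$ be a flat projective morphism whose geometric generic fiber $\cX_{\ov K}$ is a rationally connected variety, possibly singular. We call the special fiber $X_0$ a \emph{degeneration of a rationally connected variety}, and we denote its smooth locus by $X_0^{\sm}$.

In characteristic zero, a smooth projective rationally connected variety has no symmetric differentials, because it is covered by very free rational curves. These curves may break in the special fiber, and the families that they form may become inseparable. Semicontinuity does not help either, since it allows new sections to appear on $X_0$. In this paper we show that the vanishing survives all the same.

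We need some notation. For $r\geq 1$, let $\pi:J_r(X_0)\to X_0$ be the scheme of $r$-jets, which parametrizes the morphisms $\Spec k[\epsilon]/(\epsilon^{r+1})\to X_0$. The constant jets form a section of $\pi$, the \emph{zero section}. If $E$ is a vector bundle on $X_0$, an \emph{$E^\vee$-valued jet differential} is a section of $\pi^*E^\vee$ on some $J_r(X_0)$ that vanishes on the zero section. Since $J_1(X_0)=\Spec_{X_0}\Sym^\bullet\Omega^1_{X_0}$, where $\Omega^1_{X_0}$ is the sheaf of K\"ahler differentials, the jet differentials with $r=1$ form the space
\begin{equation}\label{E:J1}
\bigoplus_{m\geq 1}H^0(X_0,\Sym^m\Omega^1_{X_0}\otimes E^\vee).
\end{equation}

Our first result is the following.

\begin{ThmA}
Let $X_0$ be a degeneration of a rationally connected variety and let $E$ be a nef vector bundle on $X_0$.
\begin{enumerate}
\item Every $E^\vee$-valued jet differential on $X_0$ vanishes over $X_0^{\sm}$.
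\item If $X_0$ is smooth, then $H^0(J_r(X_0),\cO)=k$ for every $r\geq 1$, and
$$H^0(X_0,\Sym^m\Omega^1_{X_0}\otimes E^\vee)=0\quad\text{for every } m\geq 1.$$
\end{enumerate}
\end{ThmA}

In characteristic $p$, a failure of Kodaira vanishing in degree one produces a one-form with values in an anti-ample line bundle. Theorem A therefore gives our second result.

\begin{ThmB}
Let $X_0$ be a projective $k$-scheme of dimension at least two. Assume one of the following.
\begin{enumerate}
\item $X_0$ is a degeneration of a rationally connected variety, and it is weakly normal and $S_2$ (for example normal, or with normal crossings).
\item $X_0$ is a smooth Fano variety that lifts to a discrete valuation ring of characteristic zero, with arbitrary ramification.
\end{enumerate}
Then $H^1(X_0,L^{-1})=0$ for every ample line bundle $L$ on $X_0$.
\end{ThmB}

The line bundle $L$ is not required to lift. The lifting of the variety, on the other hand, is essential: Waldron--Witaszek \cite{WW} have recently found a smooth Fano fourfold in characteristic two whose cotangent bundle contains an ample line bundle.

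The behavior of Fano and rationally connected varieties under reduction modulo $p$ has been investigated by Gounelas--Javanpeykar \cite{GJ} and by Starr--Tian--Zong \cite{STZ}. Parts of Theorems A and B were known for \emph{smooth} $X_0$, each under a further hypothesis:
\begin{itemize}
\item if $X_0$ is separably rationally connected, then the symmetric differentials vanish by restriction to very free curves \cite[IV.3.8]{Kol96}, and $H^1(X_0,\cO)=0$ by Gounelas \cite{Gou};
\item if $X_0$ lifts to $W_2(k)$ and $\dim X_0\geq 2$, then $H^1(X_0,L^{-1})=H^0(X_0,\Omega^1_{X_0}\otimes L^{-1})=0$ for $L$ ample, by Deligne--Illusie and Raynaud \cite[Cor. 2.8]{DI};
\item if the absolute ramification index of $R$ is at most $p-1$, then $H^1(X_0,\cO)=0$ by Raynaud's flatness theorem for the Picard scheme \cite[Thm. 4.1.2]{Ray};
\item if $p$ does not divide the torsion order of $\cX_{\ov K}$, then $X_0$ has no one-forms, by a decomposition of the diagonal; see Totaro \cite{Tot} and \cite[\S 2]{STZ}.
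\end{itemize}
The last method rests on the action of algebraic correspondences on differential forms. Correspondences do not act on $\Sym^m\Omega^1$ for $m\geq 2$, nor on twisted forms, and these cases are our main concern. For this reason we work with maps from curves rather than with cycles.

\vspace{0.1cm}

We now describe the proof. Let $T$ be a smooth projective curve and let $X$ be a projective scheme. Two morphisms $T\to X$ are \emph{homotopic} if they are linked by a chain of rational maps $T\times B\dashrightarrow X$, where the $B$'s are smooth \emph{projective} connected curves. The source $T$ stays fixed, and rational curves are allowed to bubble off.

The first step (Theorem \ref{T:null}) takes place in characteristic zero: \emph{every morphism from a curve to a smooth projective rationally connected variety is homotopic to a constant.} We make the morphism unobstructed and let $T$ degenerate to two trees of rational curves glued at $g+1$ points. After adding rational curves, the two trees become members of one family. We can then deform one of them into the other, and the resulting map factors through $\bbP^1$. The crucial input here is Koll\'ar's theorem \cite{Kol00} on fundamental groups of open subsets of rationally connected varieties. We also use the smoothing of combs of Koll\'ar--Miyaoka--Mori \cite{KMM1} and Graber--Harris--Starr \cite{GHS}, and the device of proving geometric irreducibility by means of combs that are smooth points of a moduli space, as in Koll\'ar \cite{Kol03} and Koll\'ar--Tian \cite{KT}. The analogous statement for the \emph{cycle} given by the graph is contained in the recent work of Hu--Wu \cite{HW} (see also Tian--Xu \cite{TX}). Our proof does not use their results.

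The second step takes place on $X_0$. Homotopies specialize to every component of the special fiber of a model of $T$ along which the model is generically smooth (Proposition \ref{P:spec}). Hence each curve that meets $X_0^{\sm}$ is homotopic to a constant inside $X_0$. Taking jets at a general point of the curve, a homotopy becomes a chain of \emph{complete} curves in $J_r(X_0)$ that ends on the zero section. A jet differential must vanish along such a chain.

\vspace{0.1cm}

Section \ref{S:prel} contains the facts on rational curves and stable maps that we need. In Section \ref{S:hom}, we introduce homotopies and study their specialization. Section \ref{S:null} is devoted to the first step above. Theorems A and B are proved in Section \ref{S:main}, and some of their consequences are given in Section \ref{S:cons}.

\begin{convention}
Varieties are integral. A projective variety in characteristic zero is rationally connected if a resolution of it is. Smooth projective curves are connected, and a prestable curve is a connected projective nodal curve. A vector bundle is nef if every quotient line bundle of its pull-back to a smooth projective curve has non-negative degree.
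\end{convention}

\section{Preliminaries}\label{S:prel}

\emph{In this section, $X$ is a smooth projective rationally connected variety of dimension at least three over an algebraically closed field $\kappa$ of characteristic zero.}

\subsection{Very free curves}

A morphism $h:\bbP^1\to X$ is \emph{very free} if $h^*T_X$ is ample.

\begin{fact}\label{F:RC}
\noindent
\begin{enumerate}[(i)]
\item \label{F:RC1} Given distinct points $z_1,\dots,z_s\in\bbP^1$ and arbitrary points $x_1,\dots,x_s\in X$, there is a very free $h$ with $h(z_i)=x_i$ for all $i$.
\item \label{F:RC2} For every $x\in X$, the tangent lines at $x$ of the embedded very free curves through $x$ span $T_xX$.
\item \label{F:RC3} For every non-empty open subset $U\subseteq X$, there is a very free $h$ whose image meets $U$ and such that $\pi_1(h^{-1}(U))\to\pi_1(U)$ is surjective.
\end{enumerate}
\end{fact}
\begin{proof}
Part \eqref{F:RC1} is \cite[2.1(5)]{Kol00} and part \eqref{F:RC3} is \cite[Thm. 1.1]{Kol00}. For \eqref{F:RC2}, take a very free $h$ with $h(0)=x$. Since $H^1(h^*T_X(-2))=0$, the derivative at $0$ defines a morphism $\Hom(\bbP^1,X;0\mapsto x)\to T_xX$ that is smooth at $h$. A general deformation of $h$ in this space is an embedding by \cite[II.3.14]{Kol96}.
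\end{proof}

\subsection{Stable maps}

Let $\ov\cM_{g,m}(X)$ be the stack of $m$-pointed stable maps of genus $g$ to $X$. It is a disjoint union of proper Deligne--Mumford stacks. We use two kinds of open substacks.
\begin{itemize}
\item $\cF_g\subseteq\ov\cM_{g,0}(X)$ parametrizes the maps $f:C\to X$ with $H^1(C,f^*T_X)=0$.
\item $\cN_m\subseteq\ov\cM_{0,m}(X)$ parametrizes the \emph{free trees}, i.e. the maps $\theta:\Theta\to X$ such that $\theta^*T_X$ is nef on every component. Contracted components are allowed.
\end{itemize}
Both are smooth over the corresponding stacks of prestable curves. In particular, they are smooth, their connected components are irreducible, and the maps with smooth source are dense in them. For a free tree $\theta$ and a smooth point $q\in\Theta$, we have $H^1(\Theta,\theta^*T_X(-q))=0$. Hence the evaluation $\cN_1\to X$ is smooth, and attaching free trees to a member of $\cF_g$ gives a member of $\cF_g$.

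\begin{rmk}\label{R:irr}
Let $\cV$ be a smooth connected Deligne--Mumford stack of finite type over a field $F$. If $\cV$ receives a morphism from a non-empty geometrically connected $F$-scheme, then $\cV$ is geometrically irreducible. Indeed, the Galois group permutes the geometric components transitively. They are disjoint, and the one containing the image of the morphism is fixed.
\end{rmk}

The next lemma is due to Koll\'ar (see \cite{Kol03}). We deduce the form that we need from Fact \ref{F:RC}.

\begin{lem}\label{L:W}
For every $x\in X$, there is a variety $W\subseteq\Hom(\bbP^1,X;0\mapsto x)$ of very free curves such that the morphism $W\to X$, $w\mapsto w(\infty)$, is dominant with geometrically irreducible generic fiber.
\end{lem}
\begin{proof}
Consider the connected components $\cV$ of the fiber of $\cN_1\to X$ over $x$ whose universal curve $\cU_\cV$ dominates $X$. They exist by Fact \ref{F:RC}\eqref{F:RC1}. The stack $\cU_\cV$ is smooth and connected, since it is a component of a fiber of the first evaluation $\cN_2\to X$. So $\cU_\cV\to X$ factors through the normalization $X_\cV$ of $X$ in the algebraic closure of $\kappa(X)$ in $\kappa(\cU_\cV)$. Choose $\cV$ such that the degree $d$ of $X_\cV\to X$ is minimal.

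Suppose that $d>1$. We apply Fact \ref{F:RC}\eqref{F:RC3} to an open subset over which $X_\cV$ is \'etale, and we get a very free curve $h$ that does not lift to $X_\cV$. Fix a very free curve $c$ joining $x$ to a point of $h$. Given $\theta\in\cV$, take a rational curve contracted to $x$, and attach to it the marked point, the tree $\theta$ and the chain $c\cup h$. This defines a morphism from $\cV$ to a component $\cV'$ of the same kind, and a morphism $\cU_\cV\to\cU_{\cV'}$ over $X$. The induced map $X_\cV\to X_{\cV'}$ is an isomorphism by the minimality of $d$. But $h$ is a component of a fiber of $\cU_{\cV'}\to\cV'$, so it lifts to $X_{\cV'}$. This is a contradiction.

Thus $d=1$, i.e. the generic fiber of $\cU_\cV\to X$ is geometrically irreducible. The general member of $\cV$ is very free by \cite[Lemma 2.2]{Kol00}. We let $W$ be the scheme of very free $w$ with $(w;0)\in\cV$. The map $w\mapsto(w;0,\infty)$ makes $W$ a $\mathbb G_m$-torsor over a dense open substack of $\cU_\cV$, and the statement follows.
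\end{proof}

\section{Homotopies of maps from a curve}\label{S:hom}

In this section we define the equivalence relation used in the rest of the paper, and we prove that it is preserved by specialization. The characteristic is arbitrary.

Let $X$ be a projective scheme and let $T,B$ be smooth projective curves over an algebraically closed field $\kappa$. A rational map $\Phi:T\times B\dashrightarrow X$ is defined outside a finite set. Hence, for each $b\in B(\kappa)$, its restriction to $T\times\{b\}$ extends to a morphism $\Phi_b:T\to X$.

\begin{defin}\label{D:hom}
\emph{Homotopy} is the equivalence relation on morphisms $T\to X$ generated by $\Phi_b\sim\Phi_{b'}$, for all $B$, $\Phi$ and $b,b'\in B(\kappa)$ as above. A morphism is \emph{null} if it is homotopic to a constant morphism.
\end{defin}

\begin{rmk}\label{R:hom}
\noindent
\begin{enumerate}[(i)]
\item \label{R:hom1} The composition of a null morphism with any morphism $X\to X'$ of projective schemes is null.
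\item \label{R:hom2} Every morphism that factors through $\bbP^1$ is null. Indeed, for a rational function $\varphi$ on $T$ we can take $\Phi(t,s)=s\varphi(t)$, with $s\in\bbP^1$.
\item \label{R:hom3} Being null is unaffected by an extension $\kappa\subseteq\kappa'$ of algebraically closed fields. Indeed, a chain of homotopies over $\kappa'$ can be spread out over a $\kappa$-variety and restricted to a general closed point. So we can speak of a null point of a moduli stack.
\end{enumerate}
\end{rmk}

\begin{lem}\label{L:Hilb}
Let $C$ be a one-dimensional projective $\kappa$-scheme. Let $\eta$ be a generic point of a one-dimensional component at which $C$ is smooth, and let $T$ be the smooth projective curve with function field $\kappa(\eta)$. Let $\Sigma$ be a connected proper $\kappa$-scheme and let $Z\subseteq C\times X\times\Sigma$ be a closed subscheme, flat over $\Sigma$. Assume that $Z_\sigma\to C$ is an isomorphism over $\eta$ for each $\sigma\in\Sigma(\kappa)$. Then the morphisms $f_\sigma:T\to X$ defined by the $Z_\sigma$ are all homotopic.
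\end{lem}
\begin{proof}
Any two points of $\Sigma$ are joined by a chain of complete curves, so we may assume that $\Sigma=B$ is a smooth projective curve. Let $\zeta=(\eta,b)\in C\times B$, with $b\in B(\kappa)$. The fiber of the proper morphism $Z\to C\times B$ over $\zeta$ is $\Spec\kappa(\zeta)$. Hence this morphism is a closed embedding over the local ring at $\zeta$. That ring is a discrete valuation ring with a uniformizer coming from $B$, so the ideal of $Z$ in it is zero by flatness. Therefore $Z$ defines a rational map $\Phi:T\times B\dashrightarrow X$, and $\Phi_b=f_b$ for all $b$.
\end{proof}

\begin{cor}\label{C:Hilb}
Two morphisms $T\to X$ are homotopic if their graphs lie in the same connected component of $\Hilb(T\times X)$.
\end{cor}
\begin{proof}
The component is projective, and all its members are one-dimensional of degree one over $T$.
\end{proof}

\begin{prop}\label{P:spec}
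Let $A$ be a complete discrete valuation ring with fraction field $F$ and algebraically closed residue field $\kappa$. Let $\cX$ be a projective $A$-scheme, and let $\cC$ be a flat projective $A$-curve whose generic fiber $T$ is smooth and geometrically connected. Let $\eta$ be a generic point of $\cC_\kappa$ at which $\cC$ is smooth over $A$, and let $T_0$ be the smooth projective curve with function field $\kappa(\eta)$. Let $f:T\to\cX_F$ be a morphism, and let $f_0:T_0\to\cX_\kappa$ be the morphism obtained by extending $f$ over the discrete valuation ring $\cO_{\cC,\eta}$. If $f_{\ov F}$ is null, then $f_0$ is null.
\end{prop}
\begin{proof}
A finite extension of $F$ changes neither $T_0$ nor $f_0$, and a constant morphism specializes to a constant morphism. So it is enough to consider a rational map $\Phi:T\times B\dashrightarrow\cX_F$ defined over $F$, and to show that the morphisms $(\Phi_b)_0$, for $b\in B(\ov F)$, are all homotopic.

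The closure of the graph of $\Phi$ is flat over $B$, so it defines a morphism $B\to\Hilb(\cC\times_A\cX/A)$. Let $\Sigma$ be the reduced closure of the image, and let $Z$ be the universal family over $\Sigma$. The scheme $\Sigma$ is integral, flat and proper over the henselian ring $A$. Hence $\Sigma_\kappa$ is connected, and each $\sigma\in\Sigma(\kappa)$ is the specialization of some $b\in B(\ov F)$.

Fix such $b$ and $\sigma$, and enlarge $F$ so that $b$ is rational. Then $Z_\sigma$ is the special fiber of the schematic closure of $Z_b$. Over the generic point of $T$, the scheme $Z_b$ is the graph of $\Phi_b$. Therefore, over $\cO_{\cC,\eta}$, its closure is the graph of the extension of $\Phi_b$. It follows that $Z_\sigma\to\cC_\kappa$ is an isomorphism over $\eta$, and that $f_\sigma=(\Phi_b)_0$. We conclude by Lemma \ref{L:Hilb}.
\end{proof}

\begin{cor}\label{C:spec}
Let $X$ be a projective variety in characteristic zero. Suppose that a stable map $f:C\to X$ is a specialization in $\ov\cM_{g,0}(X)$ of a null map with smooth source. Then $f$ is null on the normalization of every irreducible component of $C$.
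\end{cor}
\begin{proof}
The specialization is realized over a complete discrete valuation ring with algebraically closed residue field. Apply Proposition \ref{P:spec} and Remark \ref{R:hom}\eqref{R:hom3}.
\end{proof}

\section{Maps from curves to rationally connected varieties}\label{S:null}

\emph{In this section, $X$ is a smooth projective rationally connected variety over an algebraically closed field $\kappa$ of characteristic zero.}

Our goal is the following result.

\begin{teo}\label{T:null}
Every morphism from a smooth projective curve to $X$ is null.
\end{teo}

By Remark \ref{R:hom}\eqref{R:hom1} we may replace $X$ with $X\times\bbP^3$, so we assume that $\dim X\geq 3$. We say that a connected component of $\cF_g$ is \emph{null} if its generic point is null. By Corollary \ref{C:spec}, all its members with smooth source are then null. The first two subsections below give two ways of modifying a map, and the third one treats a special degeneration. We combine them in the last subsection.

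\subsection{Attaching free trees}

\begin{lem}\label{L:teeth}
Let $f\in\cF_g(\kappa)$, and let $f^+$ be obtained from $f$ by attaching one-pointed free trees at distinct smooth points. If the component of $f^+$ is null, then so is the component of $f$.
\end{lem}
\begin{proof}
Let $s$ be the number of trees. Let $\cG$ be the stack parametrizing a member $f':C'\to X$ of $\cF_g$, distinct smooth points $c_1,\dots,c_s\in C'$, and trees $\theta_1,\dots,\theta_s\in\cN_1$ such that $\theta_j$ sends its marked point to $f'(c_j)$. There are two morphisms $\cG\to\cF_g$: the first one forgets the trees, and the second one attaches them. The first one is smooth because $\cN_1\to X$ is smooth. Hence the connected component of $\cG$ containing the given data dominates the component of $f$, and the second morphism sends it into the component of $f^+$. So the geometric generic member of the component of $f$ is an irreducible component of a member of the component of $f^+$. Now apply Corollary \ref{C:spec}.
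\end{proof}

\subsection{A moving lemma}

The following lemma makes a family of maps as positive as we like on the special fiber. It changes neither the family of curves nor the homotopy class on the generic fiber.

\begin{lem}\label{L:move}
Let $A=\kappa[[t]]$, with fraction field $F$. Let $\cC\to\Spec A$ be a prestable curve with smooth generic fiber and special fiber $C$, and let $D$ be an effective divisor supported in the smooth locus of $C$. For every morphism $f:\cC\to X$ there is a morphism $f':\cC\to X$ such that $f'_{\ov F}$ is homotopic to $f_{\ov F}$ and
$$H^1\bigl(C,(f'_{|C})^*T_X(-D)\bigr)=0.$$
\end{lem}
\begin{proof}
The first two steps follow \cite[\S 2]{GHS}.

\un{Step I:} Construction of a comb.

Set $G=(f_{|C})^*T_X$. A \emph{tooth} is a curve $\{c\}\times P\subset C\times X$, where $c\notin D$ is a smooth point of $C$ and $P$ is an embedded very free curve through $f(c)$. For a finite set $S$ of teeth over distinct points, let $G_S\supseteq G$ be the sheaf of rational sections of $G$ that are regular away from these points and have at most a simple pole at each of them, in the direction of the tooth.

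Suppose that $H^1(C,G_S(-D))\neq 0$. By duality, there is a non-zero map $\alpha:G_S\to\omega_C(D)$. Choose a new point $c$ with $\alpha(c)\neq 0$. By Fact \ref{F:RC}\eqref{F:RC2}, there is a tooth over $c$ whose direction is not killed by $\alpha(c)$. If we add this tooth to $S$, then $\alpha$ does not extend, so $h^1(C,G_S(-D))$ drops. After finitely many steps this group vanishes. We do the construction twice, with disjoint sets of points, and we let $S$ be the union of the two sets of teeth. Enlarging $S$ preserves the vanishing, so
\begin{equation}\label{E:teeth}
H^1(C,G_{S'}(-D))=H^1(C,G_{S'})=0\quad\text{whenever } S'\subseteq S \text{ and } |S\setminus S'|\leq 1.
\end{equation}
Let $Z\subset C\times X$ be the union of the graph of $f_{|C}$ and of the teeth in $S$.

\un{Step II:} The comb deforms to a graph.

The embedding $Z\subset C\times X$ is regular, because near $\Sing(C)$ it is a section of a smooth morphism. Let $N$ be its normal bundle. By \cite[Lemma 2.6]{GHS}, the restriction of $N$ to the graph is $G_S$, and its restriction to a tooth $P$ contains $\cO_P\oplus N_{P/X}$ with torsion cokernel. In particular $N_{|P}$ is nef. The exact sequence
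$$0\to\bigoplus_{P\in S}N_{|P}(-1)\to N\to G_S\to 0$$
and \eqref{E:teeth} show that $H^1(N)=H^1(N(-D))=0$, and that $H^0(N)\to H^0(G_S)$ is surjective. Hence $\Hilb(\cC\times X/A)$ is smooth over $A$ at $[Z]$. Let $H$ be the connected component of its $A$-smooth locus that contains $[Z]$.

By \eqref{E:teeth}, a general section of $G_S$ has a pole at each attaching point. By \cite[Lemma 2.6]{GHS} again, a general one-parameter deformation of $Z$ in $C\times X$ smooths all the attaching nodes. Let $Z'$ be a general member of such a deformation. Then $[Z']\in H(\kappa)$, and $H^1(N_{Z'}(-D))=0$ by semicontinuity. The projection $Z'\to C$ has degree one over each component and is an isomorphism over a neighborhood of $\Sing(C)$. Away from $\Sing(C)$, the curve $Z'$ is smooth. Since $Z'$ is connected, none of its components is contracted. Thus $Z'\to C$ is an isomorphism.

\un{Step III:} Lifting to $A$.

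Lift $[Z']$ to a point of $H(A)$. The corresponding subscheme maps isomorphically onto $\cC$, so it is the graph of a morphism $f':\cC\to X$. Since $N_{Z'}=(f'_{|C})^*T_X$, the required vanishing holds.

Next, extend each attaching point to a section $c$ of $\cC$. The corresponding tooth is free, so it extends to an $A$-family of embedded rational curves through $f\circ c$. The union of these families with the graph of $f$ is obtained by gluing flat $A$-schemes along sections. It is therefore flat, and it gives a point of $H(A)$ that lifts $[Z]$.

The scheme $H$ is regular and connected, so $H_F$ is irreducible. It has a rational point, hence it is geometrically irreducible by Remark \ref{R:irr}. Our two points thus lie in the same connected component of $\Hilb(\cC_{\ov F}\times X)$. Lemma \ref{L:Hilb}, applied to this component, shows that $f_{\ov F}$ and $f'_{\ov F}$ are homotopic.
\end{proof}

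\subsection{Unions of two trees}

\begin{prop}\label{P:binary}
Let $g\geq 3$ and $m=g+1$. Let $C$ be obtained by gluing two prestable curves $\Theta_1,\Theta_2$ of genus zero along $m$ pairs of smooth points. Let $f:C\to X$ be a morphism such that, on each component of $C$, all the summands of $f^*T_X$ have degree at least $m$. Then $f$ lies in a null component of $\cF_g$.
\end{prop}
\begin{proof}
Let $\cN_m^\circ\subseteq\cN_m$ be the open substack of those $(\theta;q_1,\dots,q_m)$ with $H^1(\theta^*T_X(-\sum q_j))=0$. This condition holds whenever $\theta^*T_X(-\sum q_j)$ is nef on every component. The evaluation $\cN_m^\circ\to X^m$ is smooth, and gluing along the marked points defines a morphism
$$\gamma:\cN_m^\circ\times_{X^m}\cN_m^\circ\to\cF_g.$$
The map $f$ lies in the image of $\gamma$. We proceed in three steps.

\un{Step I:} It is enough to treat the maps $\gamma(v,v)$, where $v\in\cN_m^\circ$ has smooth source.

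Fix $x\in X$ and let $W$ be as in Lemma \ref{L:W}. Choose points $y_i\in\Theta_i$ that are smooth on $C$. By Fact \ref{F:RC}\eqref{F:RC1}, there are a very free curve $c$ and distinct points $z_1,z_2,u_1,\dots,u_m\in\bbP^1$ with $c(z_i)=f(y_i)$ and $c(u_j)=x$. For $w=(w_1,\dots,w_m)\in W^m$, let $\theta_w$ be the free tree obtained from $c$ by attaching $(\Theta_i,y_i)$ at $z_i$ and $(w_j,0)$ at $u_j$. We mark $\theta_w$ in three ways:
\begin{itemize}
\item $v_1(w)$ is marked by the $m$ gluing points of $\Theta_1$;
\item $v_2(w)$ is marked by the corresponding $m$ gluing points of $\Theta_2$;
\item $v_3(w)$ is marked by the points $\infty$ of $w_1,\dots,w_m$.
\end{itemize}
All three belong to $\cN_m^\circ$. The fiber of $\ov\cM_{0,m}(X)\to\ov\cM_{0,0}(X)$ over $\theta_w$ is connected and contained in $\cN_m$, and $W^m$ is connected. So all the $v_i(w)$ lie in one connected component of $\cN_m$. Let $\cV$ be the intersection of this component with $\cN_m^\circ$. It is smooth and irreducible.

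The composition of $v_3:W^m\to\cV$ with the evaluation $\cV\to X^m$ is dominant with geometrically irreducible generic fiber. By Remark \ref{R:irr}, the generic fiber of $\cV\to X^m$ is geometrically irreducible. Since this morphism is smooth, it follows that
\begin{equation}\label{E:irr}
\cV\times_{X^m}\cV\ \text{ is irreducible.}
\end{equation}
Choose $v=(h;q_1,\dots,q_m)\in\cV$ with source $\bbP^1$. By \eqref{E:irr}, the maps $\gamma(v_1(w),v_2(w))$ and $\gamma(v,v)$ lie in the same component of $\cF_g$. The first one is $f$ with two free trees attached, at $y_1$ and at $y_2$. By Lemma \ref{L:teeth}, it is enough to show that the component of $\gamma(v,v)$ is null. Note that all the summands of $h^*T_X$ have degree at least $m-1$.

\un{Step II:} It is enough to treat the maps $h\circ\varphi$, where $\varphi:T\to\bbP^1$ has degree $2g$ and $T$ is smooth of genus $g$.

The stack $\ov\cM_{0,m}(\bbP^1,g)$ of stable maps of degree $g$ to $\bbP^1$ is irreducible, and composition with $h$ sends it to $\cN_m$. Let $\cQ$ be the inverse image of $\cN_m^\circ$. The maps $\gamma(h\circ u,h\circ u)$, for $u\in\cQ$, lie in a single component $\cT$ of $\cF_g$.

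The stack $\cQ$ contains the identity of $(\bbP^1;q_1,\dots,q_m)$ with $g-1$ more copies of the identity attached. Hence $\cT$ contains $\gamma(v,v)$ with some free trees attached. By Lemma \ref{L:teeth}, it is enough to show that $\cT$ is null.

The stack $\cQ$ also contains every $u$ with smooth source. Gluing two copies of such a $u$, we get a stable map $\varphi_0$ of genus $g$ and degree $2g$ to $\bbP^1$, with $h\circ\varphi_0\in\cT$. Since $2g-m\geq-1$, we have $H^1(\varphi_0^*T_{\bbP^1})=0$. So $\varphi_0$ lies in the closure of the stack $\cH$ of maps $\varphi:T\to\bbP^1$ of degree $2g$ from smooth curves of genus $g$.

The morphism $\cH\to\cM_g$ is smooth. Its fiber over $T$ is a non-empty open subset of a projective bundle over $\Pic^{2g}(T)$, so it is geometrically irreducible. Hence $\cH$ is irreducible. For $\varphi\in\cH$, all the summands of $\varphi^*h^*T_X$ have degree greater than $2g-2$, so $h\circ\varphi\in\cF_g$. We conclude that composition with $h$ defines a morphism $\cH\to\cT$.

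\un{Step III:} The component $\cT$ is null.

Since $g\geq 3$, the stack $\cM_g$ is generically a scheme. Let $T$ be the generic curve, defined over the function field $F$ of $\cM_g$. The members of $\cT$ with source $T$ form a smooth irreducible open subscheme $\cT_F\subseteq\Hom_F(T,X_F)$, which contains the generic point of $\cT$. It receives a morphism from the geometrically irreducible scheme $\cH_F$. By Remark \ref{R:irr}, $\cT_F$ is geometrically irreducible. By Corollary \ref{C:Hilb}, the geometric generic member of $\cT$ is homotopic to a map $h\circ\varphi$, and this map is null by Remark \ref{R:hom}\eqref{R:hom2}.
\end{proof}

\subsection{The general case}

\begin{proof}[Proof of Theorem \ref{T:null}]
We first prove the following

\un{Claim}: For $g\geq 3$, every component $\cT$ of $\cF_g$ is null.

The closure of $\cT$ in $\ov\cM_{g,0}(X)$ is proper and dominates $\ov\cM_g$, so it maps onto $\ov\cM_g$. Hence it contains a map whose source stabilizes to a union of two smooth rational curves meeting in $m=g+1$ points. After enlarging $\kappa$, we find a family of stable maps $f:\cC\to X$ over $\kappa[[t]]$ whose generic point maps to the generic point of $\cT$, and whose special fiber $C$ has this stabilization.

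The curve $C$ is obtained from its stabilization by inserting chains of rational curves at the nodes and by attaching trees of rational curves. Thus it is a union of two prestable curves of genus zero glued along $m$ pairs of points. Apply Lemma \ref{L:move} with a divisor $D$ of degree $m+1$ on each component of $C$. The vanishing of $H^1$ passes to the restriction to each component. So, on each component, all the summands of $(f')^*T_X$ have degree at least $m$. By Proposition \ref{P:binary}, $f'_{|C}$ lies in a null component of $\cF_g$. The geometric generic fiber of $f'$ lies in the same component, so it is null. It is homotopic to the geometric generic fiber of $f$, and the Claim follows.

\vspace{0.1cm}

Now let $f:T\to X$ be a morphism from a smooth projective curve of genus $g$.

\un{I Case:} $g\geq 3$.

Apply Lemma \ref{L:move} to the constant family, with $D=0$. Over a larger algebraically closed field, $f$ becomes homotopic to a member of $\cF_g$, which is null by the Claim. We conclude by Remark \ref{R:hom}\eqref{R:hom3}.

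\un{II Case:} $g\leq 2$.

Take a sufficiently ample line bundle on $T\times\bbP^1$. It has a section $s_0$ that vanishes to order exactly one along $T\times\{0\}$, and a section $s_1$ that defines a smooth curve of genus at least three. Let $\cC$ be the curve $s_0+ts_1=0$ over $\kappa[[t]]$, mapped to $X$ through the projection to $T$. This map is null on the geometric generic fiber by the previous case. So $f$ is null by Proposition \ref{P:spec}.
\end{proof}

\section{Proof of the Main Results}\label{S:main}

We return to the setting of the introduction: $\cX\to\Spec R$ is flat and projective, $\cX_{\ov K}$ is a rationally connected variety, and $X_0$ is the special fiber. The following proposition transfers Theorem \ref{T:null} to characteristic $p$.

\begin{prop}\label{P:nullp}
Let $T_0$ be a smooth projective $k$-curve. Every morphism $f_0:T_0\to X_0$ whose image meets $X_0^{\sm}$ is null.
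\end{prop}
\begin{proof}
Choose an embedding $T_0\subset\bbP^3_k$, and use $f_0$ to embed $T_0$ in the special fiber of $\bbP^3_R\times_R\cX$. This scheme is smooth over $R$ at the generic point $\eta$ of $T_0$. Lift a minimal set of local equations of $T_0$ in the special fiber at $\eta$. We get an integral locally closed subscheme, smooth of relative dimension one over $R$, whose special fiber is a dense open subset of $T_0$. Let $\cC$ be the normalization of its closure.

The scheme $\cC$ is a flat projective $R$-curve, smooth at $\eta$, and it has a morphism $f:\cC\to\cX$ that induces $f_0$. Its generic fiber $T$ is a regular connected curve in characteristic zero, and it has a rational point by Hensel's lemma. So $T$ is smooth and geometrically connected. The image of $f_{\ov K}$ meets the smooth locus of $\cX_{\ov K}$. Hence $f_{\ov K}$ lifts to a projective resolution of $\cX_{\ov K}$ that is an isomorphism over this locus. By Theorem \ref{T:null} and Remark \ref{R:hom}\eqref{R:hom1}, $f_{\ov K}$ is null. Proposition \ref{P:spec} shows that $f_0$ is null.
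\end{proof}

\begin{proof}[Proof of Theorem A]
Part (1): let $s\in H^0(J_r(X_0),\pi^*E^\vee)$ be a section that vanishes on the zero section. The scheme $J_r(X_0^{\sm})$ is smooth, so it is enough to show that $s(\xi)=0$ for every $k$-point $\xi$ of it.

Let $T$ be a smooth projective $k$-curve, and let $u:T^\circ\to\bbA^1$ be an \'etale morphism from a dense open subset. For $t\in T^\circ(k)$, the parameter $u-u(t)$ identifies the $r$-th infinitesimal neighborhood of $t$ with $\Spec k[\epsilon]/(\epsilon^{r+1})$. In this way, every $f:T\to X_0$ gives a morphism
$$T^\circ\to J_r(X_0),\qquad t\mapsto j_t(f).$$
We say that $s$ \emph{vanishes along} $f$ if $s(j_t(f))=0$ for infinitely many $t$, or equivalently for all $t$.

\un{Step I:} The jet $\xi$ is of the form $j_{t_0}(f_0)$, for some $T$, $u$, $t_0$ and $f_0$.

Choose an \'etale morphism $U\to\bbA^n$ from a smooth neighborhood $U$ of $\pi(\xi)$. The image of $\xi$ is the $r$-jet at $0$ of a polynomial map $\bbA^1\to\bbA^n$. Let $T^\circ$ be the connected component of $\bbA^1\times_{\bbA^n}U$ through $t_0=(0,\pi(\xi))$, and let $T$ be its smooth compactification. The two projections give $u$ and $f_0$.

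\un{Step II:} The vanishing of $s$ along a morphism depends only on its homotopy class.

Let $\Phi:T\times B\dashrightarrow X_0$ be a rational map such that $s$ vanishes along $\Phi_b$ for some $b\in B(k)$. The map $\Phi$ is defined outside a finite set. So, for all but finitely many $t\in T^\circ(k)$, it is defined on a neighborhood of $\{t\}\times B$, and we get a morphism from the \emph{projective} curve $B$:
$$\beta_t:B\to J_r(X_0),\qquad b'\mapsto j_t(\Phi_{b'}).$$
The section $\beta_t^*s$ is a homomorphism $(\pi\circ\beta_t)^*E\to\cO_B$ that vanishes at $b$. If it were non-zero, its image would be a quotient line bundle of negative degree, which is impossible since $E$ is nef. Thus $\beta_t^*s=0$ for all but finitely many $t$. This means that $s$ vanishes along $\Phi_{b'}$ for every $b'$.

\vspace{0.1cm}

By assumption, $s$ vanishes along the constant morphisms. The morphism $f_0$ of Step I is null by Proposition \ref{P:nullp}. By Step II, $s$ vanishes along $f_0$, and hence $s(\xi)=0$.

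Part (2): the vanishing of the symmetric differentials follows from part (1) and \eqref{E:J1}. A function on $J_r(X_0)$ is the sum of a function pulled back from $X_0$ and of a function that vanishes on the zero section. The first one is constant because $X_0$ is smooth, projective and connected. The second one is zero by part (1).
\end{proof}

To deduce Theorem B, we use the classical relation between one-forms and the kernel of Frobenius on $H^1$, which goes back to Mumford \cite{Mum} and Tango \cite{Tan} in this context. Recall that a weakly normal $k$-scheme is reduced, and that a rational function on it is regular as soon as its $p$-th power is. We write $\mathrm{Fr}$ for the absolute Frobenius.

\begin{prop}\label{P:Frob}
Let $X_0$ be a weakly normal degeneration of a rationally connected variety, and let $E$ be a nef vector bundle on $X_0$. Then the pull-back
$$\mathrm{Fr}^*:H^1(X_0,E^\vee)\to H^1(X_0,\mathrm{Fr}^*E^\vee)$$
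is injective.
\end{prop}
\begin{proof}
Let $\cB$ be the cokernel of the injection $\cO_{X_0}\to\mathrm{Fr}_*\cO_{X_0}$. It is enough to show that $H^0(X_0,\cB\otimes E^\vee)=0$. The differential induces an $\cO_{X_0}$-linear map $\cB\to\mathrm{Fr}_*\Omega^1_{X_0}$, and hence maps
\begin{equation}\label{E:B}
H^0(X_0,\cB\otimes E^\vee)\to H^0(X_0,\Omega^1_{X_0}\otimes\mathrm{Fr}^*E^\vee)\to H^0(X_0^{\sm},\Omega^1_{X_0}\otimes\mathrm{Fr}^*E^\vee).
\end{equation}
Let $a$ be a local function on $X_0$ with $da=0$ on the smooth locus, which is dense. Then $a=b^p$ for a rational function $b$, and $b$ is regular by weak normality. So the composition \eqref{E:B} is injective. On the other hand, $\mathrm{Fr}^*E$ is nef, so the second map is zero by Theorem A(1).
\end{proof}

\begin{proof}[Proof of Theorem B]
Part (1): by Proposition \ref{P:Frob}, the group $H^1(X_0,L^{-1})$ injects into $H^1(X_0,L^{-p^e})$ for every $e\geq 0$. The scheme $X_0$ is $S_2$ of pure dimension at least two, so it has depth at least two at each closed point. By the Enriques--Severi--Zariski lemma \cite[XII, Cor. 1.4]{SGA2}, the last group is zero for $e\gg 0$.

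Part (2): we may assume that the base of the lifting is complete. The lifting is smooth and its relative anticanonical bundle is ample. So it is projective, and its geometric generic fiber is a smooth Fano variety in characteristic zero. This fiber is rationally connected by \cite{Cam, KMM2}, and part (1) applies.
\end{proof}

\begin{rmk}
The proof of Theorem A only sees tensors that can be tested on curves. It gives no information on $H^0(X_0,\Omega^j_{X_0})$ for $j\geq 2$, nor on $H^i(X_0,L^{-1})$ for $i\geq 2$.
\end{rmk}

\section{Some consequences}\label{S:cons}

We end with three applications. The first one is a strong form of the Bogomolov--Sommese vanishing theorem for one-forms.

\begin{prop}\label{P:BS}
Let $X_0$ be a smooth degeneration of a rationally connected variety. Let $M$ be a line bundle with a non-zero map to $\Sym^m\Omega^1_{X_0}$ for some $m\geq 1$, or to $(\mathrm{Fr}^e)^*\Omega^1_{X_0}$ for some $e\geq 0$. Then $M$ is not nef, and its Iitaka dimension is $-\infty$.
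\end{prop}
\begin{proof}
The second case reduces to the first one through the inclusion $(\mathrm{Fr}^e)^*\Omega^1_{X_0}\subseteq\Sym^{p^e}\Omega^1_{X_0}$. Theorem A(2) with $E=M$ shows that $M$ is not nef. For $a\geq 1$, the induced map $M^a\to\Sym^{am}\Omega^1_{X_0}$ is injective. So $H^0(X_0,M^a)=0$ by Theorem A(2) with $E=\cO_{X_0}$.
\end{proof}

In particular, a smooth Fano variety that has such a subsheaf $M$, with $M$ nef or of non-negative Iitaka dimension, does not lift to any discrete valuation ring of characteristic zero. This applies to the fourfold of \cite{WW}.

In characteristic zero, the multiple fibers of a pencil on a rationally connected variety are constrained by the Riemann--Hurwitz formula on a general very free curve. The same constraint holds on a smooth reduction, whether or not it contains very free curves.

\begin{prop}\label{P:orb}
Let $X_0$ be a smooth degeneration of a rationally connected variety, and let $\varphi:X_0\dashrightarrow\bbP^1$ be a rational map with $d\varphi\neq 0$. For $a\in\bbP^1(k)$, let $m_a$ be the smallest multiplicity of a component of the divisor $\varphi^*(a)$. Then
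$$\sum_{a}\Bigl(1-\frac1{m_a}\Bigr)<2.$$
\end{prop}
\begin{proof}
The sum is finite because $d\varphi\neq 0$. Suppose that it is at least two, and let $m$ be a common multiple of the $m_a$. Then there is a non-zero rational section $s$ of $\omega_{\bbP^1}^{m}$ with a pole of order at most $m(1-1/m_a)$ at each $a$. Along a component of $\varphi^*(a)$ of multiplicity $\mu\geq m_a$, the order of $\varphi^*s$ is at least
$$m(\mu-1)-m\mu\Bigl(1-\frac1{m_a}\Bigr)=m\Bigl(\frac{\mu}{m_a}-1\Bigr)\geq 0.$$
So $\varphi^*s$ is regular in codimension one. It extends to a non-zero section of $\Sym^m\Omega^1_{X_0}$, which contradicts Theorem A(2).
\end{proof}

Finally, in dimension two Theorem B gives the whole Kodaira vanishing theorem.

\begin{prop}\label{P:surf}
Let $X_0$ be a weakly normal $S_2$ degeneration of a rational surface. Then $H^i(X_0,\omega_{X_0}\otimes L)=0$ for every $i>0$ and every ample line bundle $L$ on $X_0$.
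\end{prop}
\begin{proof}
The surface $X_0$ is Cohen--Macaulay. By Serre duality, the case $i=1$ is Theorem B(1). The case $i=2$ holds because $X_0$ is reduced of pure dimension two, so that $H^0(X_0,L^{-1})=0$.
\end{proof}

\end{document}
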